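\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{\textbf{Remark}}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Sharp bounds for Calder\'on commutators]{Sharp bounds for multilinear and generalized Calder\'on commutators on Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
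We find the exact order of growth of the Calder\'on commutator formed with $n$ Lipschitz functions $A_1,\dots,A_n$. If $k$ of them are allowed to be complex valued, its norm is at most $C\sqrt{1+k}\prod_j\|A_j'\|_\infty$, and the factor $\sqrt{1+k}$ is optimal. The bound holds for the maximal truncations, on $L^p$ for $1<p<\infty$ and from $L^1$ to $L^{1,\infty}$. It follows from a two-sided estimate, with absolute constants, for the kernels $\frac1{x-y}F\big(\frac{A(x)-A(y)}{x-y}\big)$, where $A'$ ranges over a compact convex set of any dimension and $F$ is any continuous function. In particular, such a kernel is bounded on $L^2(\R)$ for every real Lipschitz function $A$ if and only if $F\in H^1_{\mathrm{loc}}(\R)$.
\end{abstract}

\maketitle

\section{Introduction}

The Cauchy integral on the graph of a Lipschitz function $A$ depends on $A$ only through the slopes
$$
Q_A(x,y):=\frac{A(x)-A(y)}{x-y}.
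$$
Its kernel is $(1+iQ_A(x,y))^{-1}(x-y)^{-1}$, and expanding it in powers of $Q_A$ produces the Calder\'on commutators
$$
T_{A,n}f(x)=\mathrm{p.v.}\int_\R Q_A(x,y)^n\,\frac{f(y)}{x-y}\,dy .
$$
Calder\'on proved that $T_{A,1}$ is bounded on $L^2(\R)$ \cite{C1}, and later that the norm of $T_{A,n}$ grows at most exponentially in $n$ \cite{C2}. Coifman, McIntosh and Meyer \cite{CMM} obtained the bound $C(1+n)^4\|A'\|_\infty^n$, and Christ and Journ\'e \cite{CJ} lowered the exponent to $1+\delta$ for any $\delta>0$.

For real $A$, Hern\'andez, Mateu and Prat \cite{HMP1} proved the bound $Cn\|A'\|_\infty^n$, which had been announced by Verdera as joint work with Mateu. They also replaced $n$ by $\sqrt n$ for compactly supported $A$ under Dini or Besov conditions on $A'$. In a second paper \cite{HMP2} the same authors showed that
\begin{equation}\label{uniform}
\|T_{A,n}\|_{L^2\to L^2}\le C\|A'\|_\infty^n\qquad\text{for every Lipschitz } A:\R\to\R .
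\end{equation}
Their proof writes $Q_A^n$ as a contour integral of $(\lambda-Q_A)^{-1}$ and applies the theorem of \cite{CMM} to the curves $\lambda x-A(x)$.

That argument is tied to a single real function. The commutators are multilinear objects, and they make equal sense when $Q_A^n$ is replaced by a product $Q_{A_1}\cdots Q_{A_n}$, or when the functions are complex. In neither case do we know of an earlier bound that is sublinear in $n$. Moreover, \eqref{uniform} concerns principal values, and uniform estimates for the truncated and maximal operators are explicitly left aside in \cite[Section 7]{HMP2}. We settle these questions. For real functions $A_1,\dots,A_n$ there is no growth in $n$, even for the maximal operator. For complex functions the growth is exactly $\sqrt n$.

Both facts come from a general theorem on the operators
$$
T_{A,F}f(x)=\mathrm{p.v.}\int_\R F(Q_A(x,y))\,\frac{f(y)}{x-y}\,dy .
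$$
These are bounded when $F$ is smooth, by the work of Coifman, David and Meyer \cite{CDM}. For $F(q)=(1+iMq)^{-1}$, $M\ge1$, and real $A$ with $\|A'\|_\infty\le1$, the largest norm is of order $\sqrt M$. Here the upper bound is due to Murai \cite{Mu} and the lower bound to David \cite{D}. We determine the largest norm, up to absolute constants, for every continuous $F$ and every compact convex set of slopes.

The proof uses neither the $T1$ theorem nor the boundedness of the Cauchy integral, but it borrows several known ideas. Averaging dyadic shifts to recover $1/(x-y)$ is due to Petermichl \cite{P}, and expansions into shifts of growing complexity to Hyt\"onen \cite{H}. Quadratic estimates for the oscillation of slopes underlie the work of Jones \cite{J}, of Melnikov and Verdera \cite{MV}, and \cite{HMP1}. The passage between martingale inequalities and convex functions is Burkholder's method \cite{Bu}. Our lower bound places the steps of a martingale at widely separated scales, in the spirit of \cite{Bo} and \cite{D}, and our weak type estimate follows the $L^2$ method of \cite{CR}.

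\section{Notation and statement of the main results}

Let $\Omega\subset\R^N$ be a nonempty compact convex set and let $F:\Omega\to\C$ be continuous. We denote by $\Lip(\Omega)$ the set of Lipschitz maps $A:\R\to\R^N$ with $A'\in\Omega$ almost everywhere. For such a map $Q_A(x,y)\in\Omega$, and we put
$$
T_{A,F,\ve}f(x):=\int_{|x-y|>\ve}F(Q_A(x,y))\frac{f(y)}{x-y}\,dy,\qquad
T_{A,F,*}f:=\sup_{\ve>0}|T_{A,F,\ve}f| .
$$
The kernel is antisymmetric. Hence, for compactly supported step functions $f,g$, the limit
$$
\langle T_{A,F}f,g\rangle:=\lim_{\ve\to0}\int g\,T_{A,F,\ve}f
=\frac12\iint F(Q_A(x,y))\frac{f(y)g(x)-f(x)g(y)}{x-y}\,dy\,dx
$$
exists, the last integral being absolutely convergent. The norms of $T_{A,F}$ are those of this bilinear form. When $A=(A_1,\dots,A_n)$ and $F(q)=q_1\cdots q_n$ we write $T_{A_1,\dots,A_n}$ and $T_{A_1,\dots,A_n,*}$.

Our first result concerns the commutators.

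\begin{thm}\label{main}
Let $n\ge1$ and $0\le k\le n$. Let $A_1,\dots,A_n:\R\to\C$ be Lipschitz functions, at least $n-k$ of which are real valued. Then, for $1<p<\infty$,
$$
\|T_{A_1,\dots,A_n,*}\|_{L^p\to L^p}+\|T_{A_1,\dots,A_n,*}\|_{L^1\to L^{1,\infty}}\le C_p\sqrt{1+k}\,\prod_{j=1}^n\|A_j'\|_\infty .
$$
The factor $\sqrt{1+k}$ is optimal for all $k$ and $n$, already for $T_{A_1,\dots,A_n}$ on $L^2$. Moreover,
$$
\sup\big\{\|T_{A,n}\|_{L^2\to L^2}:\ A:\R\to\C,\ \|A'\|_\infty\le1\big\}\simeq\sqrt n .
$$
\end{thm}

The case $k=0$, $A_1=\dots=A_n$, $p=2$ contains \eqref{uniform}. To state the general theorem, write
$$
\delta\Phi(\alpha,\beta):=\Phi(\alpha)+\Phi(\beta)-2\Phi\Big(\frac{\alpha+\beta}2\Big).
$$

\begin{defn}
A convex function $\Phi:\Omega\to[0,\infty)$ is \emph{admissible} for $F$ if
$$
|F(\alpha)-F(\beta)|^2\le\delta\Phi(\alpha,\beta)\qquad\text{for all }\alpha,\beta\in\Omega .
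$$
We let $[F]_\Omega^2\in[0,\infty]$ be the infimum of $\sup_\Omega\Phi$ over all admissible $\Phi$, and we set $\|F\|_\Omega:=\|F\|_\infty+[F]_\Omega$.
\end{defn}

Lemma~\ref{bellman} below gives an equivalent description of $[F]_\Omega$ by dyadic martingales.

\begin{thm}\label{general}
For every $A\in\Lip(\Omega)$ and $1<p<\infty$,
\begin{equation}\label{upper}
\|T_{A,F,*}\|_{L^p\to L^p}\le C_p\|F\|_\Omega,\qquad \|T_{A,F,*}\|_{L^1\to L^{1,\infty}}\le C\|F\|_\Omega .
\end{equation}
Conversely, for $1<p<\infty$,
\begin{equation}\label{lower}
\|F\|_\Omega\le 21\sup_{A\in\Lip(\Omega)}\|T_{A,F}\|_{L^p\to L^p}.
\end{equation}
The constants do not depend on $N$, $\Omega$ or $F$.
\end{thm}

For one real function the norm can be computed. Let $V_2(F)^2$ be the supremum of $\sum_i|F(q_{i+1})-F(q_i)|^2$ over all finite increasing sequences in $[-1,1]$.

\begin{thm}\label{scalar}
For every continuous $F:[-1,1]\to\C$,
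$$
\sup_{A\in\Lip([-1,1])}\|T_{A,F}\|_{L^2\to L^2}\simeq\|F\|_\infty+V_2(F)+\bigg(\int_{-1}^1|F'(q)|^2(1-q^2)\,dq\bigg)^{1/2},
$$
where the integral is infinite if $F$ is not locally absolutely continuous in $(-1,1)$.
\end{thm}

\begin{cor}\label{H1}
Let $F:\R\to\C$ be continuous. Then $T_{A,F}$ is bounded on $L^2(\R)$ for every Lipschitz $A:\R\to\R$ if and only if $F$ belongs to the Sobolev space $H^1_{\mathrm{loc}}(\R)$.
\end{cor}

The paper is arranged as follows. Section~\ref{secconvex} turns an admissible function into estimates for the variation of $F(Q_A)$. Sections~\ref{secupper} and~\ref{secweak} prove \eqref{upper}, and Section~\ref{seclower} proves \eqref{lower}. Theorems~\ref{main} and~\ref{scalar} are deduced in Sections~\ref{secproducts} and~\ref{secscalar} by estimating $[F]_\Omega$.

The letter $C$ and the symbols $\lesssim$, $\simeq$ refer to absolute constants, and $C_p$ depends only on $p$. We make no attempt to find their best values. The mean of $f$ on an interval $I$ is $f_I$, and $\D_k(I)$ is the partition of $I$ into $2^k$ equal intervals. The Hardy--Littlewood maximal operator, in its uncentered form, is $\mathcal M$.

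\section{Convex functions and the variation of the slopes}\label{secconvex}

By a \emph{dyadic martingale} in $\Omega$ we mean a family of points $\gamma_v\in\Omega$, indexed by the binary words $v$ of length $|v|\le n$ for some $n$, such that $\gamma_v=(\gamma_{v0}+\gamma_{v1})/2$ when $|v|<n$.

\begin{lem}\label{bellman}
Let $H:\Omega\times\Omega\to[0,\infty)$ vanish on the diagonal, and let
$$
B(H):=\sup\sum_{|v|<n}2^{-|v|}H(\gamma_{v0},\gamma_{v1}),
$$
the supremum being over all dyadic martingales in $\Omega$. Then $B(H)/2$ is the infimum of $\sup\Phi$ over all convex $\Phi:\Omega\to[0,\infty)$ with $H\le\delta\Phi$. The infimum is attained if it is finite.
\end{lem}

\begin{proof}
If $H\le\delta\Phi$, the sum is at most $2\big(2^{-n}\sum_{|v|=n}\Phi(\gamma_v)-\Phi(\gamma_\emptyset)\big)\le2\sup\Phi$, by telescoping. Conversely, suppose $B(H)<\infty$, and let $\Psi(\gamma)$ be the same supremum restricted to martingales with $\gamma_\emptyset=\gamma$. Joining a martingale that starts at $\alpha$ with one that starts at $\beta$, after prolonging the shorter one by constant steps, gives
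$$
\Psi\Big(\frac{\alpha+\beta}2\Big)\ge H(\alpha,\beta)+\frac{\Psi(\alpha)+\Psi(\beta)}2 .
$$
Thus $\Phi:=(B(H)-\Psi)/2$ satisfies $0\le\Phi\le B(H)/2$ and $H\le\delta\Phi$. Being bounded and midpoint convex, it is convex.
\end{proof}

From now until the end of Section~\ref{secweak} we fix $A\in\Lip(\Omega)$ and assume, by homogeneity, that $\|F\|_\Omega\le1$. Then $|F|\le1$, and there is an admissible $\Phi$ with $0\le\Phi\le1$. For an interval $J$ with endpoints $x,y$, put
$$
m(J)=m(x,y):=F(Q_A(x,y)),\qquad \mu(J):=|J|\,\Phi(Q_A(x,y)).
$$
For a finite partition $\mathcal P$ of an interval $I$ into intervals, put
$$
\E(I,\mathcal P):=\sum_{P\in\mathcal P}\mu(P)-\mu(I),\qquad \E_k(I):=\E(I,\D_k(I)).
$$
By convexity, $0\le\E(I,\mathcal P)\le|I|$. Consequently, cutting one interval $P\in\mathcal P$ into any number of pieces increases $\E(I,\mathcal P)$ by an amount between $0$ and $|P|$.

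\begin{lem}\label{chain}
Let $I=J_0\supset J_1\supset\dots\supset J_r$ be intervals whose endpoints are division points of $\mathcal P$. Then
\begin{equation}\label{variation}
\sum_{i=1}^r|J_i|\,|m(J_i)-m(J_{i-1})|^2\le\E(I,\mathcal P).
\end{equation}
Also, for every interval $I_0$ of a dyadic lattice $\D$ and every $k\ge0$,
\begin{equation}\label{carleson}
\sum_{I\in\D,\ I\subset I_0}\E_k(I)\le k|I_0| .
\end{equation}
\end{lem}

\begin{proof}
If $\gamma=\sum_j\lambda_j\alpha_j$ is a convex combination in $\Omega$, then $\gamma=\sum_j\lambda_j(\alpha_j+\gamma)/2$ as well. Admissibility and convexity give
$$
\sum_j\lambda_j|F(\alpha_j)-F(\gamma)|^2\le\sum_j\lambda_j\,\delta\Phi(\alpha_j,\gamma)\le\sum_j\lambda_j\Phi(\alpha_j)-\Phi(\gamma).
$$
Let $\mathcal P_i$ be the partition of $J_{i-1}$ into $J_i$ and at most two other intervals. Applying the last inequality to the slopes of $A$ on these intervals, we get
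$$
|J_i|\,|m(J_i)-m(J_{i-1})|^2\le\E(J_{i-1},\mathcal P_i).
$$
The right-hand sides add up to $\E(I,\mathcal P')$ for a partition $\mathcal P'$ coarser than $\mathcal P$. This proves \eqref{variation}.

The numbers $\mu_j:=\sum_{P\in\D_j(I_0)}\mu(P)$ increase with $j$ and lie in $[0,|I_0|]$. The left side of \eqref{carleson} equals $\sum_{j\ge0}(\mu_{j+k}-\mu_j)$, so it is at most $k|I_0|$.
\end{proof}

\section{Proof of Theorem \ref{general}: the upper bound for $p\ge2$}\label{secupper}

Given an interval $I$, let $I^1,I^2,I^3$ be the first, third and fifth intervals of $\D_3(I)$. Define $\kappa_I(x,y)$ to be $1$ on
$$
(I^2\times I^1)\cup(I^3\times I^2)\cup(I^1\times I^3),
$$
to be $-1$ on the reflection of this set in the diagonal, and to be $0$ elsewhere. Then $\kappa_I$ is antisymmetric and has integral zero in each variable. On its support $|x-y|\ge|I|/8$.

For $x,y\in I$, let $m_{I,k}(x,y)$ be the value of $m$ on the smallest union of consecutive intervals of $\D_k(I)$ that contains $x$ and $y$. Set
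$$
d_{I,0}:=\kappa_I\,m(I),\qquad d_{I,k}:=\kappa_I\,(m_{I,k}-m_{I,k-1})\quad(k\ge1).
$$
Each $d_{I,k}$ is antisymmetric, bounded by $2$, and constant on products of intervals of $\D_{k+3}(I)$. Since $F$ is continuous,
\begin{equation}\label{expansion}
\kappa_I(x,y)\,m(x,y)=\sum_{k\ge0}d_{I,k}(x,y),
\end{equation}
and the partial sums are bounded by $1$.

\begin{lem}\label{HS}
For $k\ge1$ we have $\|d_{I,k}\|_{L^2(\R^2)}^2\lesssim2^{-k}|I|\,\E_k(I)$.
\end{lem}

\begin{proof}
It suffices to integrate over $x,y\in I$ with $y\ge x+|I|/8$. Let $x_k$ be the left endpoint of the interval of $\D_k(I)$ that contains $x$, and $y_k$ the right endpoint of the one that contains $y$. Then
$$
|d_{I,k}(x,y)|\le|m(x_k,y_k)-m(x_k,y_{k-1})|+|m(x_k,y_{k-1})-m(x_{k-1},y_{k-1})| .
$$
Fix $x$. For $y$ in an interval $R\in\D_{k-1}(I)$, the first term vanishes on the right half of $R$. On the left half it compares the two intervals that go from $x_k$ to the midpoint and to the right endpoint of $R$. As $R$ varies, these intervals form a nested chain, and their lengths are at least $|I|/8$. By \eqref{variation}, the squares of the differences add up to at most $8\E_k(I)/|I|$. So the integral in $y$ of the square of the first term is at most $8\cdot2^{-k}\E_k(I)$, and we integrate in $x$. The second term is treated in the same way, with $y$ fixed.
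\end{proof}

Fix a dyadic lattice $\D$ and a finite family $\mathcal F\subset\D$. Define
$$
S_{I,k}f(x):=\frac1{|I|}\int d_{I,k}(x,y)f(y)\,dy,\qquad
S_{k,*}f:=\sup_{\ell>0}\Big|\sum_{I\in\mathcal F,\ |I|\ge\ell}S_{I,k}f\Big| .
$$

\begin{lem}\label{shift}
For $k\ge0$ and $2\le p<\infty$ we have $\|S_{k,*}f\|_p\le C_p(k+1)2^{-k/p}\|f\|_p$.
\end{lem}

\begin{proof}
We begin with $p=2$. Let $D_If:=\sum_{P\in\D_{k+3}(I)}(f_P-f_I)\chi_P$, so that $S_{I,k}f=S_{I,k}(f_I\chi_I+D_If)$. Orthogonality of martingale differences, and the dyadic Carleson embedding theorem applied to \eqref{carleson}, give
\begin{equation}\label{two}
\sum_{I\in\D}\|D_If\|_2^2\le(k+3)\|f\|_2^2,\qquad \sum_{I\in\D}\E_k(I)|f_I|^2\le4k\|f\|_2^2 .
\end{equation}
Write $S_{I,k}f=u_I+c_I\chi_I$, where $c_I$ is the mean of $S_{I,k}f$ on $I$. We claim that
\begin{align}
\|u_I\|_2&\lesssim2^{-k/2}\big(\E_k(I)^{1/2}|f_I|+\|D_If\|_2\big),\label{uI}\\
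|c_I|\,|I|&\lesssim2^{-k/2}\,\E_k(I)^{1/2}\|D_If\|_2 .\label{cI}
\end{align}
For $k=0$ this holds because $\kappa_I$ has integral zero in each variable. For $k\ge1$, \eqref{uI} follows from Cauchy--Schwarz, Lemma~\ref{HS} and $\E_k(I)\le|I|$. For \eqref{cI}, antisymmetry gives $\iint d_{I,k}=0$, so that
$$
c_I|I|=\frac1{|I|}\iint d_{I,k}(x,y)D_If(y)\,dy\,dx,
$$
and Lemma~\ref{HS} applies again.

The function $u_I$ has mean zero on $I$ and is constant on the intervals of $\D_{k+3}(I)$. Divide the generations of $\D$ into $k+3$ residue classes. Within each class, the sums of the $u_I$ over successive generations are martingale differences. By Doob's inequality, \eqref{uI} and \eqref{two},
$$
\Big\|\sup_\ell\Big|\sum_{I\in\mathcal F,\ |I|\ge\ell}u_I\Big|\Big\|_2\le2(k+3)^{1/2}\Big(\sum_I\|u_I\|_2^2\Big)^{1/2}\lesssim(k+1)2^{-k/2}\|f\|_2 .
$$
For $g\ge0$, \eqref{cI} and \eqref{two} give
$$
\int g\sum_I|c_I|\chi_I\lesssim2^{-k/2}\sum_I\E_k(I)^{1/2}g_I\|D_If\|_2\lesssim(k+1)2^{-k/2}\|f\|_2\|g\|_2 .
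$$
This proves the case $p=2$.

For $p>2$, let $\mathbf Sf$ be the finite vector of partial sums in the definition of $S_{k,*}f$, so that $S_{k,*}f=|\mathbf Sf|_{\ell^\infty}$. Consider the sublinear operator
$$
\mathbf S^\#f(x):=\sup_{x\in P\in\D}\ \inf_{c}\ \frac1{|P|}\int_P|\mathbf Sf-c|_{\ell^\infty},
$$
where $c$ runs over constant vectors. Since $\mathbf S^\#f\le\mathcal M(S_{k,*}f)$, its norm on $L^2$ is $\lesssim(k+1)2^{-k/2}$. Now let $\|f\|_\infty\le1$ and $P\in\D$. On $P$, the terms $S_{I,k}f$ with $|I|\ge2^{k+3}|P|$ are constant. There are at most $k+2$ other terms with $I\supsetneq P$, each bounded by $2$. The terms with $I\subset P$ involve only $f\chi_P$, and by the case $p=2$ their maximal partial sum has mean $\lesssim1$ on $P$. Hence $\|\mathbf S^\#f\|_\infty\lesssim k+1$.

Marcinkiewicz interpolation gives $\|\mathbf S^\#f\|_p\le C_p(k+1)2^{-k/p}\|f\|_p$. Finally, $S_{k,*}f$ is bounded with compact support, and its dyadic sharp maximal function is at most $2\mathbf S^\#f$. The dyadic Fefferman--Stein inequality \cite{FS} therefore gives $\|S_{k,*}f\|_p\le C_p\|\mathbf S^\#f\|_p$.
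\end{proof}

It remains to average over lattices. Put
$$
\eta(u):=\int_\R\kappa_{[0,1]}(v+u,v)\,dv,\qquad K_\ve(h):=\frac{64}h\int_0^{|h|/\ve}\eta(u)\,du .
$$
The function $\eta$ is odd, bounded by $1$ and supported in $[-1,1]$. Also
$$
\int_0^\infty\eta=\iint_{x>y}\kappa_{[0,1]}(x,y)\,dx\,dy=\frac{1+1-1}{64}.
$$
Thus $K_\ve(h)=1/h$ for $|h|\ge\ve$, and $|K_\ve|\le64/\ve$ everywhere.

Let $R$ be a large power of $2$. For $1\le r<2$ and $0\le t<Rr$, let $\D^{r,t}$ be the lattice of the intervals $t+r2^j[i,i+1)$, $i,j\in\mathbb Z$. If $\ell=r2^j<R$, the average in $t$ of $\sum_{I\in\D^{r,t},\,|I|=\ell}\kappa_I(x,y)$ is $\eta((x-y)/\ell)$. Therefore, for $\ve<R$,
\begin{align*}
\int_1^2\frac1{Rr}\int_0^{Rr}\sum_{\substack{I\in\D^{r,t}\\ \ve\le|I|<R}}\frac{\kappa_I(x,y)}{|I|}\,dt\,\frac{dr}r
&=\int_\ve^R\eta\Big(\frac{x-y}\ell\Big)\frac{d\ell}{\ell^2}\\
&=\frac{K_\ve(x-y)-K_R(x-y)}{64}.
\end{align*}
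Let $f$ be bounded with compact support. Multiply this identity by $m(x,y)f(y)$, integrate in $y$ and use \eqref{expansion}. We obtain
$$
\sup_{1/R\le\ve<R}|T_{A,F,\ve}f-T_{A,F,R}f|\lesssim\mathcal Mf+\int_1^2\frac1{Rr}\int_0^{Rr}\sum_{k\ge0}S_{k,*}f\,dt\,\frac{dr}r ,
$$
where $S_{k,*}$ is formed with the intervals $I\in\D^{r,t}$ that meet the support of $f$ and satisfy $1/R\le|I|<R$. By Lemma~\ref{shift}, the $L^p$ norm of the right side is at most $C_p\|f\|_p$. Since $T_{A,F,R}f\to0$ pointwise as $R\to\infty$, Fatou's lemma gives
\begin{equation}\label{pge2}
\|T_{A,F,*}f\|_p\le C_p\|f\|_p,\qquad2\le p<\infty .
\end{equation}
Another use of Fatou's lemma extends this to all $f\in L^p$.

\section{Proof of Theorem \ref{general}: the weak type estimate}\label{secweak}

We show that $|\{T_{A,F,*}f>13\}|\lesssim\|f\|_1$. By homogeneity this is the weak type estimate, and interpolation with \eqref{pge2} then completes the proof of \eqref{upper}.

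Take the Calder\'on--Zygmund decomposition $f=g+b$, $b=\sum_Pb_P$, at height $1$. The intervals $P$ are dyadic and disjoint, $b_P$ is supported in $P$, and
$$
\|g\|_2^2\le2\|f\|_1,\qquad\int b_P=0,\qquad\|b_P\|_1\le4|P|,\qquad\sum_P|P|\le\|f\|_1 .
$$
The function $g$ is handled by \eqref{pge2}, and the set $E:=\bigcup_P5P$ has measure at most $5\|f\|_1$. For $x\notin E$ let
$$
o_P(x):=\sup_{y,y'\in P}|m(x,y)-m(x,y')| .
$$
Given $\ve$, at most two of the intervals $P$ are cut by the points $x\pm\ve$, and each contributes at most $2$ to $|T_{A,F,\ve}b(x)|$. For the others we use $\int b_P=0$. This gives
$$
T_{A,F,*}b(x)\le4+4\sum_P\frac{|P|^2}{\dist(x,P)^2}+4G(x),\qquad G(x):=\sum_P\frac{|P|\,o_P(x)}{\dist(x,P)} .
$$
The integral of the first sum over $\R\setminus E$ is at most $\sum_P|P|$. It is thus enough to prove the following lemma.

\begin{lem}
We have $\int_{\R\setminus E}G^2\lesssim\sum_P|P|$.
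\end{lem}

\begin{proof}
For $s\ge0$ and a dyadic interval $I$, let $\mathcal B_s(I)$ be the family of those $P$ with $|P|=2^{-s}|I|$, $P\subset11I$ and $\dist(P,I)\ge|I|$. If $x\notin E$ and $2^{s+1}|P|\le\dist(x,P)<2^{s+2}|P|$, then $P\in\mathcal B_s(I)$ for the dyadic interval $I\ni x$ of length $2^s|P|$. Hence, outside $E$,
$$
G\le\sum_{s\ge0}G_s,\qquad G_s:=\sum_Ic_I\chi_I,\qquad c_I:=2^{-s}\sup_{x\in I}\sum_{P\in\mathcal B_s(I)}o_P(x).
$$
Fix $s$. Let $n_I$ be the cardinality of $\mathcal B_s(I)$ and let $w_I:=2^{-s}n_I|I|$ be its total length. Each $P$ lies in at most $11$ of these families. So, for dyadic $I_0$,
\begin{equation}\label{w}
c_I|I|\le2w_I,\qquad\sum_Iw_I\lesssim\sum_P|P|,\qquad\sum_{I\subset I_0}w_I\lesssim|I_0| .
\end{equation}

We need a second bound for $c_I$. Recall that there are two dyadic lattices such that every interval is contained in a member of one of them of comparable length (see \cite{Me}). Let $\widehat I$ be such a member for $11I$. Any interval occurs as $\widehat I$ for boundedly many $I$, and $\widehat I\subset CI_0$ when $I\subset I_0$. Applying \eqref{carleson} to the maximal intervals $\widehat I$ in each lattice, we get
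\begin{equation}\label{hat}
\sum_{I\subset I_0}\E_s(\widehat I)\lesssim s|I_0| .
\end{equation}
Suppose $n_I\ge1$. Take $x\in I$ and two points in each $P\in\mathcal B_s(I)$, and add these $2n_I+1$ points to the division points of $\D_s(\widehat I)$. This increases $\E_s(\widehat I)$ by at most $(2n_I+1)2^{-s}|\widehat I|\lesssim w_I$. The intervals that join $x$ to the chosen points form one nested chain on each side of $x$, and their lengths are at least $|I|$. By \eqref{variation},
$$
|I|\sum_{P\in\mathcal B_s(I)}o_P(x)^2\lesssim\E_s(\widehat I)+w_I .
$$
Cauchy--Schwarz now gives
$$
c_I|I|\lesssim2^{-s/2}w_I^{1/2}\big(\E_s(\widehat I)+w_I\big)^{1/2}\le2^{-s/2}\big(\E_s(\widehat I)+w_I\big).
$$
Together with \eqref{w} and \eqref{hat}, this yields
$$
\|G_s\|_2^2\le2\sum_Ic_I\sum_{I'\subset I}c_{I'}|I'|\lesssim(s+1)2^{-s/2}\sum_Ic_I|I|\lesssim(s+1)2^{-s/2}\sum_P|P| .
$$
Taking square roots and summing in $s$ finishes the proof.
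\end{proof}

\section{Proof of Theorem \ref{general}: the lower bound}\label{seclower}

By antisymmetry, $T_{A,F}$ has the same norm on $L^p$ and on $L^{p'}$. By the Riesz--Thorin theorem it is therefore enough to prove \eqref{lower} for $p=2$. Let
$$
\mathcal N:=\sup_{A\in\Lip(\Omega)}\|T_{A,F}\|_{L^2\to L^2},
$$
which we may assume finite. Linear maps $A$ give multiples of the Hilbert transform, so $\pi\|F\|_\infty\le\mathcal N$. We shall prove that $[F]_\Omega\le20\mathcal N$.

We first compute the effect of exchanging two adjacent pieces of a polygonal graph. For $\alpha,\beta\in\Omega$ and $t>0$, set $q(t):=(t\alpha+\beta)/(t+1)$ and
$$
L(\alpha,\beta):=\int_{1/2}^{3/4}\int_u^{u+1}\big[F(\alpha)-F(q(t))\big]\frac{dt}t\,du .
$$

\begin{lem}\label{swap}
Let $B^+$ and $B^-$ be piecewise linear maps on $[-1,3]$ whose slopes on the four unit intervals are $\alpha,\alpha,\beta,\beta$ and $\alpha,\beta,\alpha,\beta$, respectively. Then
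$$
\int_{-3/4}^{-1/2}\int_0^2\frac{F(Q_{B^+}(x,y))-F(Q_{B^-}(x,y))}{y-x}\,dy\,dx=L(\alpha,\beta).
$$
\end{lem}

\begin{proof}
Let $x=-u$. We have $Q_{B^\pm}(x,y)=q(t)$, where $t$ is the length of the part of $[x,y]$ with slope $\alpha$ divided by the length of the part with slope $\beta$. Use $t$ as the variable of integration wherever it is finite. On a piece of slope $\beta$, $y-x$ is proportional to $1+1/t$, and on a piece of slope $\alpha$ it is proportional to $1+t$. Hence
\begin{align*}
\int_0^2\frac{F(Q_{B^+}(x,y))}{y-x}\,dy&=F(\alpha)\log\frac{u+1}u+\int_{u+1}^\infty\frac{F(q(t))}{t(t+1)}\,dt,\\
\int_0^2\frac{F(Q_{B^-}(x,y))}{y-x}\,dy&=\int_u^\infty\frac{F(q(t))}{t(t+1)}\,dt+\int_u^{u+1}\frac{F(q(t))}{t+1}\,dt .
\end{align*}
Subtract, and use $\frac1{t(t+1)}+\frac1{t+1}=\frac1t$.
\end{proof}

\begin{lem}\label{random}
For every dyadic martingale in $\Omega$,
$$
\Sigma:=\sum_{|v|<n}2^{-|v|}|L(\gamma_{v0},\gamma_{v1})|^2\le4\mathcal N^2 .
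$$
\end{lem}

\begin{proof}
Fix a large integer $M$. We construct labelled subintervals of $[0,1]$, called blocks and cells. The only block of generation $0$ is $[0,1]$, labelled by the empty word. A block of generation $j<n$ with label $v$ is divided into $M$ equal cells of generation $j$, all labelled $v$. Each cell $Z$ receives a random sign $\sigma_Z$, and its four quarters are blocks of generation $j+1$. From left to right, their labels are
$$
v0,\ v0,\ v1,\ v1\quad\text{if }\sigma_Z=1,\qquad\qquad v0,\ v1,\ v0,\ v1\quad\text{if }\sigma_Z=-1 .
$$
The positions of the cells are deterministic, and the signs are independent with mean zero. The label of a cell depends only on the signs of the cells that strictly contain it.

Let $A(0)=0$, let $A'=\gamma_v$ on each block of generation $n$ with label $v$, and let $A'=\gamma_\emptyset$ outside $[0,1]$. The mean of $A'$ on any block or cell with label $v$ is then $\gamma_v$.

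For a cell $Z$ with label $v$, put $L_Z:=L(\gamma_{v0},\gamma_{v1})$. Let $Z'$ and $Z''$ be the images of $[-3/4,-1/2]$ and $[0,2]$ under the increasing affine map of $[-1,3]$ onto $Z$. The cells with label $v$ have total length $2^{-|v|}$, so $\sum_Z|Z||L_Z|^2=\Sigma$. We test $T_{A,F}$ on
$$
f:=\chi_{[0,1]},\qquad g:=\sum_Z\sigma_Z\overline{L_Z}\,\chi_{Z'} .
$$
The random variables $\sigma_Z\overline{L_Z}$ are orthogonal and $|Z'|=|Z|/16$. Hence $\mathbb E\|g\|_2^2=\Sigma/16$, and
\begin{equation}\label{test}
|\mathbb E\langle T_{A,F}f,g\rangle|\le\mathcal N\,\Sigma^{1/2}/4 .
\end{equation}

Fix a cell $Z$ and all signs except $\sigma_Z$, and let $A^\pm$ be the maps obtained for $\sigma_Z=\pm1$. The number $L_Z$ is the same in both cases. The derivatives of $A^+$ and $A^-$ agree outside $Z''$ and have the same mean on $Z''$, so $A^+=A^-$ outside $Z''$. Therefore
$$
\langle(T_{A^+,F}-T_{A^-,F})f,\chi_{Z'}\rangle=\int_{Z'}\int_{Z''}\frac{F(Q_{A^+}(x,y))-F(Q_{A^-}(x,y))}{x-y}\,dy\,dx .
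$$
Let $B^\pm$ be the maps that are affine on each quarter of $Z$ and agree with $A^\pm$ at the endpoints of the quarters. They also agree with $A^\pm$ at the endpoints of the cells of the next generation, and on all of $Z$ if there is no such generation. So $|A^\pm-B^\pm|\le|Z|\operatorname{diam}(\Omega)/(4M)$ on $Z$. Since $\dist(Z',Z'')=|Z|/8$, we get
$$
|Q_{A^\pm}-Q_{B^\pm}|\le4\operatorname{diam}(\Omega)/M\qquad\text{on }Z'\times Z''.
$$
By Lemma~\ref{swap} and the uniform continuity of $F$, the last double integral equals $-\frac{|Z|}4(L_Z+o(1))$ as $M\to\infty$, uniformly in $Z$ and in the signs.

Now average over $\sigma_Z$, then over the other signs, and sum in $Z$. As $\sum_Z|Z|=n$ and $|L_Z|\lesssim\|F\|_\infty$, we find
$$
\mathbb E\langle T_{A,F}f,g\rangle=-\Sigma/8+o(1).
$$
Letting $M\to\infty$ and comparing with \eqref{test} proves the lemma.
\end{proof}

By Lemmas~\ref{bellman} and~\ref{random}, there is a convex function $\Phi_0$ with $0\le\Phi_0\le2\mathcal N^2$ and $|L|^2\le\delta\Phi_0$. It remains to pass from $L(\alpha,\beta)$ to $F(\alpha)-F(\beta)$. Write
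$$
L(\alpha,\beta)=\int_0^\infty\big[F(\alpha)-F(q(t))\big]w(t)\frac{dt}t,\qquad w(t):=\big|[\tfrac12,\tfrac34]\cap[t-1,t]\big| .
$$
Note that $w=1/4$ on $[3/4,4/3]$. Let $c_1:=\int_0^\infty w(t)\,dt/t$, and let $c_0:=\frac12\log\frac43$ be the contribution of $[3/4,4/3]$ to this integral. Exchanging $\alpha$ and $\beta$ replaces $q(t)$ by $q(1/t)$, so
$$
L(\alpha,\beta)-L(\beta,\alpha)=c_1\big(F(\alpha)-F(\beta)\big)-\int_0^\infty\big[F(q(t))-F(q(1/t))\big]w(t)\frac{dt}t .
$$
The range $[3/4,4/3]$ contributes zero to the last integral. If $\osc_{[\alpha,\beta]}F$ denotes the diameter of the image of the segment $[\alpha,\beta]$, we deduce
\begin{equation}\label{absorb}
c_1|F(\alpha)-F(\beta)|\le2\,\delta\Phi_0(\alpha,\beta)^{1/2}+(c_1-c_0)\osc_{[\alpha,\beta]}F .
\end{equation}
Because the slopes of the chords of a convex function increase, $\delta\Phi_0(\alpha',\beta')\le\delta\Phi_0(\alpha,\beta)$ whenever $\alpha',\beta'\in[\alpha,\beta]$. Apply \eqref{absorb} to all such pairs and take the supremum. This gives
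$$
c_0\osc_{[\alpha,\beta]}F\le2\,\delta\Phi_0(\alpha,\beta)^{1/2}.
$$
Thus $4c_0^{-2}\Phi_0$ is admissible for $F$, and $[F]_\Omega\le\sqrt8\,\mathcal N/c_0\le20\mathcal N$. The proof of Theorem~\ref{general} is complete.

\section{Proof of Theorem \ref{main}: products of slopes}\label{secproducts}

We may assume that $\|A_j'\|_\infty\le1$ for all $j$. Let $\Omega\subset\C^n$ be the product of $k$ closed unit discs and $n-k$ copies of $[-1,1]$, and let $F(q)=q_1\cdots q_n$. In view of Theorem~\ref{general}, the upper bound follows from the next lemma.

\begin{lem}
Let $U(q):=\sum_j(1-|q_j|^2)$ and $\Phi:=e^{-U/2}$. Then $\Phi$ is convex, $0\le\Phi\le1$ on $\Omega$, and
$$
|F(\alpha)-F(\beta)|^2\lesssim(1+k)\,\delta\Phi(\alpha,\beta)\qquad\text{for all }\alpha,\beta\in\Omega .
$$
\end{lem}

\begin{proof}
The function $U$ is concave and nonnegative on $\Omega$, which gives the first two assertions. Put $P_j(q):=\prod_{i\ne j}q_i$. From $|q_j|^2\le e^{-(1-|q_j|^2)}$ we get $|F|\le\Phi$ and $|P_j|\le e^{1/2}\Phi$. Write
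$$
\alpha=\gamma+h,\qquad\beta=\gamma-h,\qquad r:=\sum_j|h_j|^2,\qquad s:=\operatorname{Re}\sum_jh_j\overline{\gamma_j}.
$$
Then $\Phi(\gamma+th)=\Phi(\gamma)e^{ts+t^2r/2}$, and so
\begin{equation}\label{cosh}
\Phi(\alpha)+\Phi(\beta)=2\Phi(\gamma)e^{r/2}\cosh s\ge2\Phi(\gamma)\Big(1+\frac{r+s^2}2\Big).
\end{equation}

Suppose first that $r+|s|\ge1$. The last factor in \eqref{cosh} is then at least $9/8$. Hence
$$
9\,\delta\Phi(\alpha,\beta)\ge\Phi(\alpha)+\Phi(\beta)\ge|F(\alpha)-F(\beta)|\ge\tfrac12|F(\alpha)-F(\beta)|^2 .
$$

Suppose now that $r+|s|<1$, and let $q=\gamma+th$ with $|t|\le1$. Then $\Phi(q)\le e\,\Phi(\gamma)$. Since $P_j=F\,\overline{q_j}+(1-|q_j|^2)P_j$, we have
$$
\frac d{dt}F(q)=\sum_jh_jP_j(q)=F(q)\sum_jh_j\overline{q_j}+\sum_jh_j(1-|q_j|^2)P_j(q).
$$
The real part of $\sum_jh_j\overline{q_j}$ is $s+tr$. Only the $k$ complex coordinates contribute to its imaginary part, which is therefore at most $\sqrt{kr}$ in absolute value. By Cauchy--Schwarz, the last sum is at most $e^{1/2}\Phi(q)\sqrt{rU(q)}$ in absolute value. As $U\Phi\le1$, we obtain
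$$
\Big|\frac d{dt}F(q)\Big|^2\lesssim\Phi(q)^2\big(s^2+r^2+kr+rU(q)\big)\lesssim(1+k)\,\Phi(\gamma)(r+s^2).
$$
By \eqref{cosh}, $\Phi(\gamma)(r+s^2)\le\delta\Phi(\alpha,\beta)$. Integration in $t$ ends the proof.
\end{proof}

For the lower bound, let $\Omega$ be the closed unit disc and $F(q)=q^n$. Since $\|F\|_\infty=1$, we may assume $n\ge2$. Put $\theta:=\pi/(2n)$ and consider the dyadic martingale
$$
\gamma_\emptyset:=(\cos\theta)^n,\qquad\gamma_{v0}:=\frac{e^{i\theta}\gamma_v}{\cos\theta},\qquad\gamma_{v1}:=\frac{e^{-i\theta}\gamma_v}{\cos\theta}\qquad(|v|<n).
$$
It stays in $\Omega$, and $\gamma_{v0}^n=-\gamma_{v1}^n$. Since $\cos\theta\ge e^{-\theta^2}$ for $0\le\theta\le\pi/4$,
$$
|F(\gamma_{v0})-F(\gamma_{v1})|\ge2(\cos\theta)^{n^2}\ge2e^{-\pi^2/4}.
$$
Lemma~\ref{bellman} gives $[F]_\Omega^2\gtrsim n$. By \eqref{lower}, there is a map $A:\R\to\C$ with $\|A'\|_\infty\le1$ and $\|T_{A,n}\|_{L^2\to L^2}\gtrsim\sqrt n$.

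To see that $\sqrt{1+k}$ is optimal for all $k\le n$, take $A_1=\dots=A_k$ to be such a map for the exponent $k$, and $A_j(x)=x$ for $j>k$. This proves Theorem~\ref{main}.

\section{Proof of Theorem \ref{scalar}: one real Lipschitz function}\label{secscalar}

Let $\Omega=[-1,1]$, $\rho(q):=1-|q|$ and $W:=\int_{-1}^1|F'|^2\rho$. Since $\rho\le1-q^2\le2\rho$, Theorem~\ref{general} reduces the proof to showing that
\begin{equation}\label{equiv}
[F]_\Omega^2\simeq V_2(F)^2+W .
\end{equation}
For $J=[\alpha,\beta]$ let $\tau_J(q):=\dist(q,\R\setminus J)$. If $\Phi$ is convex and $\nu:=\Phi''$ is its second derivative, a positive measure on $(-1,1)$, then
\begin{equation}\label{tent}
\delta\Phi(\alpha,\beta)=\int\tau_J\,d\nu\qquad\text{for }-1<\alpha<\beta<1 .
\end{equation}

Suppose that $\Phi$ is admissible. Letting $J$ increase to $(-1,1)$ in \eqref{tent}, we get $\int\rho\,d\nu\le2\sup\Phi$. For non-overlapping intervals $J_i\subset(-1,1)$ we have $\sum_i\tau_{J_i}\le\rho$. Hence, by the continuity of $F$, $V_2(F)^2\le2\sup\Phi$. Next, for $0\le\varphi\in C_c(-1,1)$ and small $t>0$,
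$$
\int\varphi(q)\frac{|F(q+t)-F(q-t)|^2}{t^2}\,dq\le\int\varphi*\frac{\tau_{[-t,t]}}{t^2}\,d\nu,
$$
and the right side tends to $\int\varphi\,d\nu$ as $t\to0$. So $F\in H^1_{\mathrm{loc}}(-1,1)$ and $4|F'|^2dq\le d\nu$, which gives $W\le\frac12\sup\Phi$. This proves one inequality in \eqref{equiv}.

Conversely, assume that $V_2(F)$ and $W$ are finite. Let $h:=\mathcal M(\rho^{1/2}F'\chi_{(-1,1)})$, so that $\|h\|_2^2\lesssim W$. Let $v(q)$ be the square of the $2$-variation of $F$ on $[-1,q]$. Then $v$ is nondecreasing, and $|F(\alpha)-F(\beta)|^2\le v(\beta)-v(\alpha)$ for $\alpha<\beta$. Define
$$
d\nu:=\frac{h^2\,dq+dv}\rho\qquad\text{on }(-1,1).
$$
We claim that, for $J=[\alpha,\beta]\subset(-1,1)$,
\begin{equation}\label{claim}
|F(\alpha)-F(\beta)|^2\lesssim\int\tau_J\,d\nu .
\end{equation}

Call $J$ short if $|J|\le\min_J\rho$. In that case $\rho$ varies on $J$ by a factor of at most $2$. So, for every $q\in J$,
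$$
|F(\alpha)-F(\beta)|^2\le\Big(\int_J|F'|\Big)^2\le2|J|^2\frac{h(q)^2}{\rho(q)} .
$$
Averaging against $\tau_J$, whose integral is $|J|^2/4$, gives \eqref{claim}.

In general, put $\alpha':=\alpha+\rho(\alpha)/2$ and $\beta':=\beta-\rho(\beta)/2$. The intervals $[\alpha,\alpha']$ and $[\beta',\beta]$ are short, and $\tau_{J'}\le\tau_J$ whenever $J'\subset J$. If $\alpha'\ge\beta'$, then $J$ is a union of two short intervals and \eqref{claim} follows. Otherwise it remains to treat $[\alpha',\beta']$. On this interval $\rho(q)\le\rho(\alpha)+q-\alpha\le3(q-\alpha)$, and likewise $\rho(q)\le3(\beta-q)$. Thus $\rho\le3\tau_J$ there, and
$$
|F(\alpha')-F(\beta')|^2\le\int_{[\alpha',\beta']}dv\le3\int\tau_J\,d\nu .
$$
This proves \eqref{claim}.

Now define $\Phi(q):=\int_{[0,q]}(q-t)\,d\nu(t)$ for $0\le q<1$ and $\Phi(q):=\int_{[q,0)}(t-q)\,d\nu(t)$ for $-1<q<0$. Then $\Phi''=\nu$ and
$$
0\le\Phi\le\int\rho\,d\nu\lesssim W+V_2(F)^2 .
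$$
Extend $\Phi$ continuously to $[-1,1]$. By \eqref{tent} and \eqref{claim}, $C\Phi$ is admissible. This completes the proof of \eqref{equiv} and of Theorem~\ref{scalar}.

\begin{proof}[Proof of Corollary \ref{H1}]
Let $F\in H^1_{\mathrm{loc}}(\R)$ and $\|A'\|_\infty\le M$. Theorem~\ref{scalar} applies to $F(M\,\cdot)$ and $A/M$, because the $2$-variation is at most the total variation. So $T_{A,F}$ is bounded.

If $F\notin H^1_{\mathrm{loc}}(\R)$, the same theorem gives an $M$, functions $A_j$ with $\|A_j'\|_\infty\le M$, and step functions $f_j,g_j$ such that
$$
|\langle T_{A_j,F}f_j,g_j\rangle|>j\,\|f_j\|_2\|g_j\|_2 .
$$
After translations, $f_j$ and $g_j$ are supported in an interval $I_j$, and the $I_j$ are disjoint. Let $A'=A_j'$ on $I_j$ and $A'=0$ elsewhere. Then $Q_A=Q_{A_j}$ on $I_j\times I_j$, so $T_{A,F}$ is unbounded.
\end{proof}

\begin{rem}
For $F(q)=q^n$, the three terms in Theorem~\ref{scalar} are at most $1$, $2$ and $2/\sqrt3$, which gives \eqref{uniform} once more. For $F(q)=(1+iMq)^{-1}$ with $M\ge1$, the first two are bounded and the third is comparable to $\sqrt M$. This recovers the results of Murai \cite{Mu} and David \cite{D}.

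The term $V_2(F)$ cannot be omitted. For a positive integer $j$, let $F(q)=\sin\big(j^{-1}\log\frac1{1-q}\big)$ on $[0,1-e^{-\pi j^2}]$ and $F=0$ elsewhere. The other two terms are then bounded, while $V_2(F)^2\ge2j$.
\end{rem}

\begin{rem}
Let $K$ be an odd continuous kernel on $\R^2\setminus\{0\}$, homogeneous of degree $-1$. On the graph of $A$ it equals $K(1,Q_A(x,y))/(x-y)$. By Corollary~\ref{H1}, $K$ defines an $L^2$-bounded operator on all Lipschitz graphs, over all lines, if and only if its restriction to the unit circle belongs to $H^1$. In particular, Lipschitz continuity on the circle is sufficient, and H\"older continuity of any order less than $1$ is not.
\end{rem}

\end{document}
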